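\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\hdone}{\mathcal{H}^1}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dist}{\mathrm{dist}}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A polynomial time approximation scheme for Gilbert's network problem with arbitrary concave costs}
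\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem, posed by Gilbert in 1967, of routing given masses between given pairs of points in $\R^d$ when the cost per unit length is a concave function of the total load.
It is known as the \emph{mailing problem} in branched transport and as \emph{uniform multicommodity buy-at-bulk} in network design.
For general concave costs only logarithmic approximation ratios have been available, even in the plane.
We prove that the problem has a randomised polynomial time approximation scheme in every fixed dimension, with the masses and the concave cost being part of the input.
The proof alternates between two equivalent formulations, a \emph{pattern-based} one, in which paths interact through their loads, and a \emph{network-based} one of urban planning type, in which each mass follows a shortest path.

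\bigskip\noindent\textbf{Keywords:} optimal networks, branched transport, mailing problem, urban planning, buy-at-bulk, approximation scheme

\bigskip\noindent\emph{2020 MSC:} 68W25, 90B10, 49Q22, 90C27
\end{abstract}

\section{Introduction}

This paper is concerned with the computation of almost optimal transport networks in Euclidean space.
One is given a list of origins and destinations together with a cost that rewards the sharing of roads.
The question is whether a network whose cost is within any prescribed factor $1+\varepsilon$ of the optimum can be found in polynomial time.

\paragraph{Gilbert's problem.}
In the model of \cite{Gil67}, a mass $m_j$ has to be sent from $x_j$ to $y_j$ for $j=1,\ldots,n$.
Paths may meet anywhere, and a stretch with total load $m$ costs $\tau(m)$ per unit length, where $\tau$ is concave and nondecreasing.
A constant cost gives the Steiner forest problem, so the problem is NP-hard \cite{GGJ77}.
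The cost $m^\alpha$ gives the mailing problem of branched transport \cite{BCM09,CDM19}, and $\min(m,M)$ gives the rent-or-buy problem.
A formal statement follows in Section~\ref{sec:gilbert}.

\paragraph{Approximation algorithms.}
On graphs the problem is called uniform buy-at-bulk network design.
Tree embeddings yield the ratio $O(\log n)$ \cite{AA97,FRT04}, and a constant ratio is impossible under a standard complexity assumption \cite{And04}.
Constant ratios are known for a single sink \cite{GMM09} and for rent-or-buy \cite{GKPR07}; see \cite{GH26} for a recent account.
In Euclidean space there are polynomial time approximation schemes for the Steiner tree \cite{Aro98} and the Steiner forest \cite{BKM15,CHJ18}, where the load plays no role.
Czumaj et al.\ \cite{CCG11} obtained quasi-polynomial schemes for geometric buy-at-bulk problems in which the sources ship to given sinks and the total demand is polynomially bounded.
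Capacitated vehicle routing, another problem that couples length and load, has very recently been shown to admit a polynomial scheme \cite{FGM26}.
For Gilbert's problem with general pairs and a general concave cost we are not aware of any previous constant ratio, even in the plane and even in quasi-polynomial time.

\paragraph{Patterns and networks.}
Brancolini and Wirth \cite{BW16} proved that transport with the concave cost $\min(am,m+\sigma)$ is equivalent to urban planning, where one pays for building a network and all mass then travels along shortest paths of the induced metric.
Lohmann, Schmitzer, and Wirth \cite{LSW22} extended this to all concave costs.
For finitely many demands the equivalence is elementary, and on graphs it is the familiar description of a concave cost by cable types.
It is the organising idea of this paper.
In the network formulation the demands no longer interact, so that each may be detoured separately and only distances have to be remembered.
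In the pattern formulation one can instead exploit subadditivity when paths are bundled.

\paragraph{Main result of the paper.}
Theorem~\ref{thm:main} gives a polynomial time approximation scheme for Gilbert's problem in every fixed dimension, for all masses and all concave costs.
Two obstacles keep the usual dynamic programme over a quadtree from working.
First, it would have to remember which of many demands leaves a cube through which point.
We show that the demands can be collected at hubs which are read off from any previously computed network, at a loss of a small fraction of the cost of that network (Proposition~\ref{prop:hubs}).
Second, where $\tau$ is nearly linear, bundling saves nothing, and the errors of the $\log n$ levels of the quadtree add up.
We show that once hubs have been introduced this factor drops to $\log\log n$, which is small enough (Proposition~\ref{prop:layered}).

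\paragraph{Origin of the techniques.}
Random dissections, portals, and patching are due to Arora \cite{Aro98}, and our patching is close in spirit to the sparsity-sensitive one of \cite{KNW21}.
Inner and outer distances at portals appear in \cite{ARR98}, and shifting goes back to \cite{Bak94}.
Treating all far-going terminals of a small cell alike is an idea of \cite{BKM15}.
Setting aside badly cut objects, and using a known solution to compute a better one, follow \cite{CFS21}.
Lemma~\ref{lem:shortcuts} is a light spanner statement in the regime of \cite{LL92,BFN19}; its proof is a simple case of the clustering and potential method of \cite{CW18,BLW17,LS23}.
Everything we need is proved below.

The rest of this section introduces the two formulations.
Section~\ref{sec:formulations} relates them and normalises the input.
Section~\ref{sec:scheme} states the main theorem and its two ingredients, and Section~\ref{sec:proofs} contains their proofs.

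\subsection{Gilbert's problem}\label{sec:gilbert}

Fix $d\geq2$. An \emph{instance} consists of at most $n$ \emph{demands} $(x_j,y_j,m_j)\in\R^d\times\R^d\times(0,\infty)$ and a finite list of \emph{types} $(\sigma_i,b_i)\in[0,\infty)^2\setminus\{(0,0)\}$, which defines the cost
\[
\tau(0)=0,\qquad \tau(m)=\min_i\,(\sigma_i+b_im)\quad\text{for }m>0.
\]
After deleting dominated types we have $\sigma_0<\sigma_1<\ldots$ and $b_0>b_1>\ldots$. The function $\tau$ is concave, nondecreasing, and subadditive.

A \emph{pattern} $\chi=(\chi_j)$ assigns to each demand a loop-free polygonal path $\chi_j$ from $x_j$ to $y_j$. Its \emph{load} and its \emph{cost} are
\[
m_\chi(x)=\sum_{j\,:\,x\in\chi_j}m_j,\qquad \M[\chi]=\int_{\R^d}\tau(m_\chi)\,\de\hdone.
\]

\begin{problem}[Gilbert's problem]
Find a pattern whose cost is as close as possible to $\OPT=\inf_\chi\M[\chi]$.
\end{problem}

\begin{remark}[General concave costs]\label{rem:oracle}
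All nonzero loads lie between $m_{\min}=\min_jm_j$ and $W=\sum_jm_j$. On this range any nondecreasing concave cost vanishing at $0$, such as $m^\alpha$, is within a factor $1+\varepsilon$ of its linear interpolant at the points $m_{\min}(1+\varepsilon)^k$. Thus a cost given by an evaluation oracle can be replaced by a list of about $1+\varepsilon^{-1}\log(W/m_{\min})$ types.
\end{remark}

\subsection{Urban planning with prescribed pairs}

A \emph{cable} is a segment together with a type, and a \emph{network} $\Sigma$ is a finite family of cables, which we also identify with their union.
The type of a point $x\in\Sigma$ is the highest type $i$ of a cable containing it, and $b_\Sigma(x)=b_i$ is the \emph{friction} at $x$.
For a path $\gamma$ in $\Sigma$ let $\len_\Sigma(\gamma)=\int_\gamma b_\Sigma$, and let $d_\Sigma$ be the associated shortest path distance.
The \emph{building cost} and the \emph{energy} of $\Sigma$ are
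\[
\B[\Sigma]=\sum_{\text{cables }e}\sigma_{\mathrm{type}(e)}\,\hdone(e),\qquad
\En[\Sigma]=\B[\Sigma]+\sum_jm_j\,d_\Sigma(x_j,y_j).
\]
With the two types $(0,a)$ and $(\sigma,1)$ this is the urban planning model of \cite{BW16} for a prescribed transport plan.

\subsection{Notation and useful notions}

\begin{itemize}
\item \textbf{Length.} We write $|\Gamma|=\hdone(\Gamma)$. Closed balls are denoted by $B(x,r)$.
\item \textbf{Fast parts of a network.} $\Sigma_i$ is the union of the cables of $\Sigma$ of type at least $i$.
\item \textbf{Levels.} A \emph{level} is one of the numbers $1,2,4,\ldots$.
\item \textbf{Direct service.} To serve a mass $m$ \emph{directly} from $x$ to $y$ is to add the cable $[x,y]$ with the best type for $m$. Building and using it costs $|x-y|\tau(m)$.
\item \textbf{Constants.} We fix $0<\varepsilon\leq\frac14$. Constants $C$ depend only on $d$, while $O(\cdot)$ may also depend on $\varepsilon$. The symbol $o(1)$ refers to $n\to\infty$ for fixed $d$ and $\varepsilon$. Since $n$ is only an upper bound on the number of demands, we may assume it to be large.
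\item \textbf{Model of computation.} As usual in computational geometry we count operations on real numbers, including square roots and drawing uniform random numbers.
\end{itemize}

\section{Formulations of Gilbert's problem}\label{sec:formulations}

We first record the discrete case of the equivalence from \cite{BW16,LSW22}, and then reduce to instances in which the relevant quantities are polynomially bounded.

\subsection{Equivalence between the formulations}

\begin{proposition}[Equivalence of the energies]\label{prop:equiv}
If a pattern $\chi$ runs in a network $\Sigma$, then
\begin{equation}\label{eq:equiv}
\M[\chi]\leq\B[\Sigma]+\sum_jm_j\,\len_\Sigma(\chi_j).
\end{equation}
Conversely, for every pattern $\chi$ there is a network $\Sigma$ with at most $Cn^2$ cables and $\En[\Sigma]\leq\M[\chi]$. In particular $\OPT=\inf_\Sigma\En[\Sigma]$.
\end{proposition}

\begin{proof}
At a point of type $i$ we have $\tau(m_\chi)\leq\sigma_i+b_im_\chi$, and integration gives \eqref{eq:equiv}.

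Given $\chi$, regard the union of its paths as a finite graph and give each edge the best type for its load. This network $\tilde\Sigma$ satisfies $\En[\tilde\Sigma]\leq\M[\chi]$.
Let $\tilde\chi$ consist of shortest paths in $\tilde\Sigma$, made unique by an infinitesimal positive perturbation of the edge weights. Then $\M[\tilde\chi]\leq\En[\tilde\Sigma]$, and any two paths of $\tilde\chi$ are disjoint or meet in a single subpath.
The end points of these subpaths cut the union of the paths into at most $Cn^2$ arcs, along each of which the set of passing demands is constant.
Replacing each arc by a straight cable of the best type for its load gives a network of energy at most $\M[\tilde\chi]$.
\end{proof}

\subsection{Normalised instances}

\begin{definition}[Normalised instance]
An instance is \emph{normalised} if
\begin{itemize}
\item[(N1)] $1\leq\tau(m_j)\leq n^{O(1)}$ for all $j$,
\item[(N2)] $\varepsilon\leq\sigma_i\leq n^{O(1)}$ and $\sigma_{i+1}\geq(1+\varepsilon)\sigma_i$ for all $i$,
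\item[(N3)] $x_j$ and $y_j$ are distinct points of $\Z^d\cap[0,n^{O(1)}]^d$ for all $j$.
\end{itemize}
\end{definition}

A nonempty normalised instance has $O(\log n)$ types and $1\leq\OPT\leq n^{O(1)}$. Summing a geometric series, we see that every network satisfies
\begin{equation}\label{eq:types}
\sum_i\sigma_i|\Sigma_i|\leq\tfrac2\varepsilon\,\B[\Sigma].
\end{equation}

\begin{lemma}[Normalisation]\label{lem:normal}
If normalised instances can be approximated in polynomial time with expected ratio $1+C\varepsilon$, then so can all instances, with a larger $C$.
\end{lemma}

\begin{proof}
Split the demands into groups by cutting the range of $\tau(m_j)$ at the numbers $(n/\varepsilon)^{(u+k)/\varepsilon}$, $k\in\Z$, with $u$ uniform in $[0,1)$.
Consider a pattern $\chi$, a point $x$, and the largest mass $m^*$ of a demand through $x$.
The demands with $\tau(m_j)\leq\frac\varepsilon n\tau(m^*)$ satisfy $\sum\tau(m_j)\leq\varepsilon\tau(m_\chi(x))$.
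The other demands through $x$ lie in at most two groups, and with probability at least $1-\varepsilon$ in a single one.
By subadditivity, the optima of the groups have expected sum at most $(1+2\varepsilon)\OPT$, so the groups may be solved separately.

Within a group, scale $\tau$ so that $\tau(m_{\min})=1$. This gives (N1).
Delete the types with $\sigma_i>\tau(W)$, round each $\sigma_i$ up to the form $\varepsilon(1+\varepsilon)^k$ with $k\geq0$, and delete dominated types. This gives (N2) and raises $\tau$ on $[m_{\min},W]$ by at most a factor $1+2\varepsilon$.

Scale space so that $\max_j|x_j-y_j|=n\tau(W)/\varepsilon$. This number is at most $\OPT$. Hence we may move all terminals to $\Z^d$ and serve the displacements directly, at cost $C\varepsilon\OPT$. Demands with $x_j=y_j$ are dropped.
Now $\OPT\leq n^{O(1)}$, so by (N2) a network of energy at most $2\OPT$ has length at most some explicit $\Delta=n^{O(1)}$. None of its components contains two origins at distance greater than $\Delta$.
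Thus $\OPT$ is additive over the classes of the transitive closure of the relation $|x_j-x_{j'}|\leq\Delta$. After a translation each class satisfies (N3).
\end{proof}

\section{The approximation scheme}\label{sec:scheme}

The scheme improves a given network by cutting the demands into legs and solving the instance formed by the legs. Below, $\OPT$ and $\En$ refer to a fixed normalised instance.

\subsection{Layered instances}

\begin{definition}[Layered instance, local pattern]
Let $A\geq1$. An \emph{$A$-layered instance} has the same types as the given instance. Its demands $(p_k,q_k,w_k)$ are called \emph{legs}, and each leg has a level $\ell_k$, such that
\begin{itemize}
\item[(L1)] $|p_k-q_k|\leq A\ell_k$, and every ball of radius $\ell$ contains $p_k$ for at most $A$ legs of level $\ell$,
\item[(L2)] $\sum_k\ell_k\tau(w_k)\leq A\log n\cdot\OPT$,
\item[(L3)] the number of legs and all $\ell_k$, $|p_k|$, $\tau(w_k)$ are at most $n^A$.
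\end{itemize}
The energy of a network for these demands is denoted by $\En'$. A pattern for the legs is \emph{local} if it has at most $n^A$ segments and $\chi_k\subset B(p_k,A\ell_k)$ for all $k$.
\end{definition}

\begin{proposition}[Reduction to a layered instance]\label{prop:hubs}
There are $A=A(d,\varepsilon)$ and a randomised polynomial time algorithm which, given a normalised instance and a network $S$ of finite energy, computes an $A$-layered instance with the following properties. Every network $\Sigma$ satisfies $\En[\Sigma]\leq\En'[\Sigma]$, and there is a local pattern $\chi$, depending on the random choices, with
\[
\Ex\,\M[\chi]\leq(1+3\varepsilon)\OPT+\varepsilon\,\En[S].
\]
\end{proposition}

\begin{proposition}[Approximation of layered instances]\label{prop:layered}
For every constant $A$ there is a randomised polynomial time algorithm which, given an $A$-layered instance, computes a network $\Sigma$ such that every local pattern $\chi$ satisfies
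\[
\Ex\,\En'[\Sigma]\leq(1+\varepsilon)\M[\chi]+\varepsilon\,\OPT.
\]
\end{proposition}

\subsection{Approximation of Gilbert's problem}

\begin{theorem}[Approximation scheme]\label{thm:main}
For every $d\geq2$ and $\varepsilon>0$ there is a randomised algorithm which, given any instance of Gilbert's problem in $\R^d$, runs in time polynomial in the size of the instance and returns a pattern of expected cost at most $(1+\varepsilon)\OPT$.
\end{theorem}

\begin{remark}[Scope of the result]
With Remark~\ref{rem:oracle}, the theorem covers the mailing problem for every $\alpha\in[0,1]$, multicommodity rent-or-buy, and urban planning with prescribed pairs. It also covers branched transport from one source to finitely many sinks for any concave cost.
It does not address the variant with several sources and sinks in which the pairing is optimised as well.
The exponent of the running time depends on $d$ and $\varepsilon$, and the constants are far too large for practical use.
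\end{remark}

\section{Proof of Theorem~\ref{thm:main} and of Propositions~\ref{prop:hubs} and~\ref{prop:layered}}\label{sec:proofs}

We begin with three lemmas that involve only lengths. We then prove the two propositions, and finally deduce the theorem.

\subsection{Shortcuts and other preliminary results}

The first lemma is a weak form of well-known bounds, cf.\ \cite{KW91}.

\begin{lemma}[Spanning trees with many leaves]\label{lem:leaves}
Let $\lambda$ be the largest number of leaves of a spanning tree of a finite connected simple graph with at least two vertices. Then at most $10\lambda$ vertices of the graph have degree at least three.
\end{lemma}

\begin{proof}
A spanning tree with $\lambda$ leaves has fewer than $2\lambda$ vertices of tree degree different from two, and they cut it into fewer than $2\lambda$ paths.
Hence, with at most $10\lambda$ exceptions, a vertex $u$ and the next two vertices on either side of it all have tree degree two.
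Suppose that such a $u$ has an edge $uv$ outside the tree, and let the tree path from $u$ to $v$ begin with $u,u_1,u_2$. Replace the edge $u_1u_2$ by $uv$.
Then $u_1$ becomes a leaf. If $v=u_2$, no leaf is lost. Otherwise $u_2$ also becomes a leaf and at most the leaf $v$ is lost. Both cases contradict the choice of $\lambda$.
\end{proof}

\begin{lemma}[Cheap shortcuts]\label{lem:shortcuts}
For every $\eta>0$ there is $\Lambda=\Lambda(d,\eta)$ with the following property.
To any connected finite union of segments $\Gamma\subset\R^d$ one can add at most $C|\Gamma|$ segments, called links, of total length at most $\eta|\Gamma|$, such that any $x,y\in\Gamma$ are joined in the enlarged set by a path of length at most $\Lambda\max(|x-y|,1)$.
\end{lemma}

\begin{proof}
Let $M\geq6\sqrt d$ be a large integer and $r_k=(10M)^k$.
At the beginning of step $k=0,1,\ldots$ we have a tree $T_k$ whose edges are parts of $\Gamma$ or earlier links. Its edges have length at most $r_k$, and every point of $\Gamma$ can reach one of its vertices by a path of length at most $r_k$. We write $|T_k|$ for the sum of its edge lengths.
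For $T_0$ we take a spanning tree of a subdivision of $\Gamma$. Put $r=r_k$ and $R=Mr$.

\emph{Clusters.}
Choose a maximal set of vertices with mutual distances in $T_k$ greater than $4R$. Assign every vertex to the nearest chosen one, breaking ties by a fixed order.
The resulting \emph{clusters} are disjoint subtrees of diameter at most $8R$. If there are at most two, we stop.
Otherwise each cluster contains all vertices within $2R$ of its centre, and so has length at least $2R-r\geq R$.

\emph{Links.}
Any two points at distance at most $3r$ lie in one of the cubes $3r(z+[0,2]^d)$, $z\in\Z^d$. Group these cubes into \emph{blocks} of $M^d$ cubes according to $\lfloor z/M\rfloor$.
For each cube, form a star on the set of clusters having a vertex in it. For each block, choose a spanning forest of the union of its stars.
Go through the edges of these forests. Unless the two clusters are already joined by an edge of $T_k$ or a link of this step, join two of their vertices by a link of length at most $6\sqrt d\,r\leq R$.

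If $x,y\in\Gamma$ and $|x-y|\leq r$, then $x$ and $y$ reach vertices of $T_k$ in a common cube. Their clusters are joined by a path in one of the forests, and this path uses at most two edges of each star. Thus $x$ and $y$ are now joined by a path of length at most $CM^dR$.

\emph{The next tree.}
Let $G$ be the simple graph on the clusters formed by the edges of $T_k$ and the new links, and let $\lambda$ be as in Lemma~\ref{lem:leaves}.
A cluster incident to a new link is a leaf of the spanning tree of $G$ induced by $T_k$, or has degree at least three in $G$. So there are at most $11\lambda$ such clusters.
The links of one block form a forest, and each cluster meets at most $C$ blocks. Hence there are at most $C\lambda$ new links, of total length at most $C\lambda r$.

Join the clusters according to a spanning tree of $G$ with $\lambda$ leaves and delete the leaf clusters. This gives a nonempty tree $T_{k+1}$, which every point of $\Gamma$ reaches within length $r+8R+R\leq r_{k+1}$. For large $M$,
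\[
|T_k|-|T_{k+1}|\geq\lambda R-C\lambda r\geq\lambda R/2.
\]
The process therefore terminates. Summing over $k$, there are at most $C|\Gamma|$ links, of total length at most $C|\Gamma|/M\leq\eta|\Gamma|$.

Finally, given $x,y$, take the least $k$ with $|x-y|\leq r_k$. If step $k$ was completed, they are joined by a path of length at most $CM^{d+1}r_k$. Otherwise the process stopped at a step $k'\leq k$, and any two points of $\Gamma$ are joined by a path of length at most $19Mr_{k'}$. Since $r_k\leq10M\max(|x-y|,1)$, the claim follows.
\end{proof}

\begin{lemma}[Distance to long paths]\label{lem:attach}
Let $c\geq1$ and let $\V$ be a finite family of paths whose lengths are levels. Let $D_\ell(x)$ be the distance from $x$ to the union of the paths $\pi\in\V$ with $|\pi|\geq\ell$.
Let $\nu$ be a finite measure on $\R^d$. For each level $\ell$ let $\nu_\ell\leq\nu$ be a measure with $\nu_\ell(E)\leq\diam E$ whenever $\diam E\leq5c\ell$. Then
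\[
\sum_\ell\int_{\{D_\ell\leq c\ell\}}\frac{D_\ell}{\ell}\,\de\nu_\ell\leq2c\,\nu(\R^d)+30c^2\sum_{\pi\in\V}|\pi|.
\]
\end{lemma}

\begin{proof}
Let $U_\pi=\{x:\dist(x,\pi)\leq2c|\pi|\}$, a set of diameter at most $5c|\pi|$.
We consider only pairs $(x,\ell)$ with $D_\ell(x)\leq c\ell$. Assign such a pair to a longest $\pi$ with $x\in U_\pi$ and $|\pi|<\ell$, if there is one.

Fix $x$ and let $(x,\ell_1)$ be its pair of least level. There is $\pi'\in\V$ with $|\pi'|\geq\ell_1$ and $\dist(x,\pi')\leq c\ell_1$, so $x\in U_{\pi'}$.
An unassigned pair $(x,\ell)$ thus has $\ell_1\leq\ell\leq|\pi'|$ and $D_\ell(x)\leq c\ell_1$.
The sum of $D_\ell(x)/\ell$ over these pairs is at most $2c$. Since $\nu_\ell\leq\nu$, the unassigned pairs contribute at most $2c\,\nu(\R^d)$.

Now fix $\pi$. We have $\nu_\ell(U_\pi)\leq5c|\pi|$ for $\ell>|\pi|$, so its pairs with $\ell\in\{2|\pi|,4|\pi|\}$ contribute at most $10c^2|\pi|$.
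Among its other pairs let $(x_1,\ell_1)$ have the least level, and take $\pi'$ with $|\pi'|\geq\ell_1\geq8|\pi|$ and $\dist(x_1,\pi')\leq c\ell_1$.
Every $x\in U_\pi$ has $\dist(x,\pi')\leq c\ell_1+5c|\pi|\leq2c\ell_1$, so $U_\pi\subset U_{\pi'}$.
As $\pi'$ is longer than $\pi$, a pair $(x,\ell)$ assigned to $\pi$ must have $\ell\leq|\pi'|$, and hence $D_\ell(x)\leq2c\ell_1$.
The pairs with $\ell\geq\ell_1$ therefore contribute at most $4c\cdot5c|\pi|$.
\end{proof}

\subsection{Reduction to a layered instance}

Fix a normalised instance and a network $S$ of finite energy. Each demand has two \emph{ends}, located at $x_j$ and $y_j$. They are \emph{active} at level $\ell$ if $|x_j-y_j|\geq4\sqrt d\,\ell$.
A \emph{cell} of level $\ell$ is a cube $\ell(z+[0,1)^d)$, $z\in\Z^d$, which contains an end active at that level.
The \emph{annulus} of the cell is the set of points whose distance from its centre lies in $[\sqrt d\,\ell,2\sqrt d\,\ell]$. Every path serving an active end in the cell crosses the annulus.

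\begin{definition}[Hubs and legs]
Let $J=J(d,\varepsilon)$ be a large integer. Choose $u\in[1,2]$ and $\kappa\in\{0,\ldots,J-1\}$ uniformly and independently.
The \emph{hub} $h_K$ of a cell $K$ of level $\ell$ is a point of $S$ of highest type on the sphere of radius $u\sqrt d\,\ell$ about the centre of $K$, with ties broken lexicographically.
The levels $\lambda_a=2^{\kappa+(a-1)J}$, $a\geq1$, are called \emph{selected}.

Let demand $j$ be active at $\lambda_1,\ldots,\lambda_r$ but not at $\lambda_{r+1}$, where $r\geq0$. Let $h_a$ and $h_a'$ be the hubs of the cells of level $\lambda_a$ containing $x_j$ and $y_j$. We replace the demand by \emph{legs} of mass $m_j$ between consecutive points of
\[
x_j,\ h_1,\ \ldots,\ h_r,\ h_r',\ \ldots,\ h_1',\ y_j.
\]
The $a$-th leg from either end has level $\lambda_a$, so the middle leg has level $\lambda_{r+1}$. Finally, legs which join the same two cells or terminals are merged by adding their masses.
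\end{definition}

\begin{proof}[Proof of Proposition~\ref{prop:hubs}]
The legs can be computed in polynomial time, and $\En\leq\En'$ is the triangle inequality for $d_\Sigma$.

\emph{Step 1: the instance is layered.}
Property (L3) is clear. A leg of level $\ell$ has length at most $C\ell$. Its end points are hubs of level $\ell$ or $2^{-J}\ell$, or points of $\Z^d$ if $\ell<2^J$. This gives (L1).

Let $\mu_K$ be the mass of the demands with an active end in the cell $K$ of level $\ell$. In any pattern this mass crosses every sphere in the annulus of $K$. By subadditivity and the coarea inequality the pattern costs at least $\ell\tau(\mu_K)$ there.
The annuli of one level have bounded overlap, so $\sum_K\ell\tau(\mu_K)\leq C\,\OPT$ for each level.
Using balls of radius $\frac12$ we find in the same way that $\sum_{z\in\Z^d}\tau(\mu_z)\leq2\OPT$, where $\mu_z$ is the mass of the demands with an end at $z$.
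Each leg of level $\ell$ is incident to a cell $K$ of level $2^{-J}\ell$, or to a terminal $z$ if $\ell<2^J$. Its mass is at most $\mu_K$ or $\mu_z$, and each $K$ or $z$ is incident to $O(1)$ legs. Summing over the $O(\log n)$ levels gives (L2).

\emph{Step 2: pieces.}
By Proposition~\ref{prop:equiv} there is a network $\Sigma$ with at most $Cn^2$ cables and $\En[\Sigma]\leq(1+\varepsilon)\OPT$. By (N2) its length is $n^{O(1)}$. Let $\gamma_j$ be a loop-free shortest path from $x_j$ to $y_j$ in $\Sigma$.

Consider an end $e$ of demand $j$, located at $x$, and follow $\gamma_j$ from $x$. If the path reaches distance $2\ell$ from $x$, let the \emph{piece} $\pi_{e,\ell}$ be its subpath of length $\ell$ starting at the first point at distance $\ell$ from $x$.
Up to the end of this piece the path stays in $B(x,2\ell)$. The pieces of one end follow each other without overlapping, so
\begin{equation}\label{eq:pieces}
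\sum_\ell\len_\Sigma(\pi_{e,\ell})\leq d_\Sigma(x_j,y_j).
\end{equation}
Let $\eta\leq\frac12$ be small. A piece $\pi$ is \emph{$i$-good} if $|\pi\setminus\Sigma_i|\leq\eta|\pi|$, and its \emph{type} $i(\pi)$ is the largest such $i$. At least an $\eta$-fraction of $\pi$ has friction at least $b_{i(\pi)}$, whence
\begin{equation}\label{eq:piecetype}
b_{i(\pi)}|\pi|\leq\len_\Sigma(\pi)/\eta.
\end{equation}

The hubs satisfy a similar bound. Let $h_{e,\ell}$ be the hub of the cell of level $\ell$ containing the active end $e$.
A shortest path of demand $j$ in $S$ crosses every sphere of the annulus, and on each sphere the hub has the least friction. So $\ell\,\Ex\,b_S(h_{e,\ell})$ is at most the value of $\len_S$ on the part of that path in the annulus.
The annulus lies at distance between $\frac12\sqrt d\,\ell$ and $\frac52\sqrt d\,\ell$ from $x$, so each point belongs to it for at most three levels. Therefore
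\begin{equation}\label{eq:hubtype}
\sum_{\ell\text{ active}}\ell\,\Ex\,b_S(h_{e,\ell})\leq3\,d_S(x_j,y_j).
\end{equation}

\emph{Step 3: enlarging the network.}
Fix a type $i$ and put $c=5\sqrt d$. As in Vitali's covering lemma, go through the $i$-good pieces in order of decreasing length and keep those which are disjoint from all pieces kept before.
The resulting family $\V_i$ does not depend on $u$ or $\kappa$, and its total length is at most $2|\Sigma_i|$. Every $i$-good piece of length $\ell$ meets a member of $\V_i$ of length at least $\ell$.
We add the following cables of type $i$.
\begin{itemize}
\item[(a)] Cover $\pi\setminus\Sigma_i$ for each $\pi\in\V_i$. This takes length at most $2\eta|\Sigma_i|$.

\item[(b)] Call $\pi,\pi'\in\V_i$ adjacent if $\dist(\pi,\pi')\leq2c\ell$ for some selected level $\ell\leq\min(|\pi|,|\pi'|)$. Realise a spanning forest of this graph by shortest segments.
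Root the forest and charge each segment to its child $\pi$. Its length is at most $2c$ times the largest selected level not exceeding $|\pi|$, which has expectation at most $2|\pi|/J$. So the expected total length is at most $C|\Sigma_i|/J$.

\item[(c)] Define $D_\ell$ from $\V_i$ as in Lemma~\ref{lem:attach}. Join each hub $h\in S_i$ of a selected level $\ell$ with $D_\ell(h)\leq c\ell$ by a shortest segment to a member of $\V_i$ of length at least $\ell$.

The radius defining $h_K$ is uniformly distributed on an interval of length at least $\ell$. Hence for Borel sets $E\subset S_i$ the probability of $h_K\in E$ is at most $\min(|E'|,\diam E')/\ell$, where $E'$ is the part of $E$ in the annulus of $K$.
A set of diameter at most $5c\ell$ meets at most $C$ annuli of level $\ell$. So for a suitable $C$ the measures
\[
\nu(E)=|E\cap S_i|,\qquad\nu_\ell(E)=\frac\ell C\sum_{K\text{ of level }\ell}\mathbb P(h_K\in E\cap S_i)
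\]
satisfy the hypotheses of Lemma~\ref{lem:attach}. Each level is selected with probability $1/J$, independently of the hubs. The expected total length is therefore at most $C(|S_i|+|\Sigma_i|)/J$.

\item[(d)] Let $\Gamma_i$ be the union of $\V_i$ and the segments from (b) and (c). Add the links of Lemma~\ref{lem:shortcuts} for each component of $\Gamma_i$. Their expected length is at most $C\eta(|S_i|+|\Sigma_i|)$.
\end{itemize}
Doing this for all $i$ gives a network $\Sigma^+\supset\Sigma$ with $n^{O(1)}$ cables. Note that $S$ itself is not added. By \eqref{eq:types},
\begin{equation}\label{eq:build}
\Ex\,\B[\Sigma^+]\leq\B[\Sigma]+\frac C\varepsilon\Big(\eta+\frac1J\Big)\big(\B[\Sigma]+\B[S]\big).
\end{equation}
Any two points $z,z'$ of a component of $\Gamma_i$ are joined in $\Sigma^+$ by a path of length at most $\Lambda\max(|z-z'|,1)$ and friction at most $b_i$.

\emph{Step 4: spokes.}
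Let the end $e$ be active at the selected level $\ell$, and write $\pi=\pi_{e,\ell}$ and $h=h_{e,\ell}$. Let $i$ be the smaller of $i(\pi)$ and the type of $h$ in $S$.
The piece $\pi$ meets some $\pi'\in\V_i$ with $|\pi'|\geq\ell$ at a point $z$, and $|z-h|\leq2\ell+\frac52\sqrt d\,\ell\leq c\ell$.
So $h$ was joined in (c) to a member of $\V_i$, which equals $\pi'$ or is adjacent to it. Thus $z$ and $h$ lie in the same component of $\Gamma_i$.
They are joined by a path, the \emph{spoke}, of length at most $c\Lambda\ell$. By \eqref{eq:piecetype},
\begin{equation}\label{eq:spoke}
\len_{\Sigma^+}(\text{spoke})\leq c\Lambda\big(\len_\Sigma(\pi)/\eta+\ell\,b_S(h)\big).
\end{equation}

\emph{Step 5: a local pattern.}
Let demand $j$ follow $\gamma_j$ and visit each of its hubs by running along the spoke and back. The hubs are visited in the right order, since $B(x_j,2\lambda_r)$ and $B(y_j,2\lambda_r)$ are disjoint if $r\geq1$.
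Cutting this walk at the hubs gives a path for each leg. For $a\leq r$ the two paths of level $\lambda_a$ stay within distance $C\Lambda\lambda_a$ of $x_j$ and $y_j$, respectively.

Put $\ell=\lambda_{r+1}$, so that $|x_j-y_j|<4\sqrt d\,\ell$. If $\gamma_j\subset B(x_j,2\ell)\cup B(y_j,2\ell)$, then the middle path stays within distance $C\Lambda\ell$ of $x_j$.
Otherwise some point of $\gamma_j$ lies outside both balls. Then both ends have pieces $\pi,\tilde\pi$ of length $\ell$, lying before and after that point.
With $i=\min(i(\pi),i(\tilde\pi))$, they meet members of $\V_i$ of length at least $\ell$ at points $z,\tilde z$ with $|z-\tilde z|\leq2c\ell$. By (b) these points lie in one component of $\Gamma_i$.
We replace the part of $\gamma_j$ between them by a \emph{bridge} of length at most $2c\Lambda\ell$ with
\begin{equation}\label{eq:bridge}
\len_{\Sigma^+}(\text{bridge})\leq2c\Lambda\big(\len_\Sigma(\pi)+\len_\Sigma(\tilde\pi)\big)/\eta.
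\end{equation}
Again the middle path stays within distance $C\Lambda\ell$ of $x_j$.

Spokes and bridges occur only at selected levels. By \eqref{eq:pieces}, \eqref{eq:hubtype}, \eqref{eq:spoke}, and \eqref{eq:bridge}, the expected value of $\len_{\Sigma^+}$ on the whole walk of demand $j$ is at most
\[
d_\Sigma(x_j,y_j)+\frac{C\Lambda}{\eta J}\big(d_\Sigma(x_j,y_j)+d_S(x_j,y_j)\big).
\]
For each merged leg take the path of least $\len_{\Sigma^+}$ among those of its constituents, and erase its loops. For large $A$ this is a local pattern $\chi$. By \eqref{eq:equiv} and \eqref{eq:build},
\[
\Ex\,\M[\chi]\leq\En[\Sigma]+C\Big(\frac\eta\varepsilon+\frac1{\varepsilon J}+\frac{\Lambda}{\eta J}\Big)\big(\En[\Sigma]+\En[S]\big).
\]
Choose first $\eta$, which determines $\Lambda$, and then $J$, so that the coefficient in front of the last bracket is at most $\varepsilon$. Since $(1+\varepsilon)^2\leq1+3\varepsilon$, the proof is complete.
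\end{proof}

\subsection{Approximation of layered instances}

Fix an $A$-layered instance and a local pattern $\chi$, which is not known to the algorithm. In this section $O(\cdot)$ and $o(1)$ may depend on $A$. Let $P$ and $g$ be the smallest powers of two with
\[
P\geq(\log n)^2,\qquad g\geq(\log\log n)^2.
\]

We first move $p_k$ and $q_k$ to nearest points of $(\ell_k/P)\Z^d$ and serve the displacements directly. By (L2) this costs $o(1)\OPT$. Extending the paths of $\chi$ and erasing loops raises $\M[\chi]$ by at most the same amount.
Legs with $p_k=q_k$ are dropped. After enlarging $A$, the new instance is layered and the new pattern is local; we keep the notation.

\begin{definition}[Random dissection]
Let $L=n^{O(1)}$ be a power of two such that $[-L/2,L/2]^d$ contains all balls $B(p_k,A\ell_k)$. Let $\omega$ be uniform in $[-3L/2,-L/2)^d$.
The \emph{cubes} of the dissection arise from the root $\omega+[0,2L)^d$ by repeated subdivision into $2^d$ children, down to \emph{leaves} of side $s_0<1/P$. Here $s_0=n^{-O(1)}$ is a power of two fixed in the proof of Lemma~\ref{lem:structure}.
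For a power of two $s\leq L$, the \emph{$s$-grid} consists of the hyperplanes $\{x_a=v\}$ with $1\leq a\leq d$ and $v\in\omega_a+s\Z$.
\end{definition}

The \emph{corners} of $\chi$ are the end points of its segments and the intersection points of non-parallel segments. There are $n^{O(1)}$ of them, and almost surely none lies on the $s_0$-grid.
For a hyperplane $H$ let $X(H)=\sum_{x\in H}\tau(m_\chi(x))$, and let $X_s$ be the sum of $X(H)$ over the $s$-grid.
We shall use the coarea inequality together with averaging over $\omega_a$, that is,
\begin{equation}\label{eq:average}
\int_\R X(\{x_a=v\})\,\de v\leq\M[\chi],\qquad
\Ex_{\omega_a}\sum_{v\in\omega_a+s\Z}F(v)=\frac1s\int_\R F(v)\,\de v
\end{equation}
for any $F\geq0$ not depending on $\omega_a$. In particular $\Ex\,sX_s\leq d\,\M[\chi]$.

\begin{definition}[Tiles]
A \emph{tile} of the hyperplane $\{x_a=v\}$ is a subset given by conditions $x_{a'}\in\omega_{a'}+s[z_{a'},z_{a'}+1)$ for all $a'\neq a$, where $z_{a'}\in\Z$ and the \emph{side} $s$ is any integer power of two.
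For a tile $f$ of side $s(f)$, let $w(f)$ be the total mass of the legs with $\ell_k\geq s(f)/P$ whose path meets $f$.
Among the $2^{d-1}$ children of a tile, one with the largest $w$ is \emph{heavy}, with ties broken by a fixed order. The others are \emph{light}. Put
\[
\Phi=\sum_fs(f)\,\tau(w(f)),
\]
where $f$ runs over the light tiles with $s_0\leq g\,s(f)\leq L$ which lie in the $g\,s(f)$-grid.
\end{definition}

Almost surely no path meets the $s_0$-grid on the relative boundary of a tile. The next lemma is where the factor $\log n$ is reduced to $\log\log n$.

\begin{lemma}[Light tiles]\label{lem:light}
We have $\Ex\,\Phi=o(1)\M[\chi]$.
\end{lemma}

\begin{proof}
By (L1) and locality, at most $N=O(P^d+\log n)$ legs contribute to any $w(f)$.
Fix a hyperplane $H=\{x_a=v\}$ without corners and consider its tiles of side between $s_0/g$ and $2L/g$. They form a forest under inclusion. For $t\geq0$ let $n(t)$ be the number of light tiles in this forest, other than roots, with $w(f)>t$.

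The tiles with $w>t$ and their ancestors form a finite subforest. If a light tile has $w>t$, then so does its heavy sibling. Hence $n(t)$ is at most the number of leaves of the subforest. These leaves are disjoint tiles with $w>t$.
In each of them, the legs of mass at least $t/(2N)$ have total mass greater than $t/2$, and they meet the tile at points with $m_\chi\geq t/(2N)$. It follows that
\[
n(t)\leq2\sum_{x\in H\,:\,m_\chi(x)>0,\ t\leq2Nm_\chi(x)}\min\Big(1,\frac{m_\chi(x)}t\Big).
\]
Write $\tau(m)=\int_{[0,m)}\de\tau$, where the measure $\de\tau$ has the atom $\sigma_0$ at $0$. Concavity gives $\tau'(t)\leq\tau(m)/m$ for $t>m$, so
\[
\int_{[0,2Nm]}\min\Big(1,\frac mt\Big)\,\de\tau(t)\leq(1+\ln2N)\,\tau(m).
\]
Therefore the light tiles in question satisfy
\[
\sum_f\tau(w(f))=\int n(t)\,\de\tau(t)\leq2(1+\ln2N)\,X(H).
\]
The left-hand side depends on $v$ and on the $\omega_{a'}$ with $a'\neq a$, but not on $\omega_a$. Applying \eqref{eq:average} with $s=g\,s(f)$ for each tile size, we obtain
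\[
\Ex\,\Phi\leq\frac{2d(1+\ln2N)}g\,\M[\chi].
\]
Since $\ln N=O(\log\log n)$, the claim follows.
\end{proof}

Let $Q_k$ be the smallest cube containing both $p_k$ and $q_k$. It is not a leaf. The algorithm discards some legs, and serves them directly, according to the following two rules.
\begin{itemize}
\item[(D1)] Discard leg $k$ if $P\ell_k\leq L$ and $B(p_k,A\ell_k)$ meets the $P\ell_k$-grid.
\item[(D2)] For each cube $Q$, among the remaining legs with $Q_k=Q$, keep the $g^{d+1}$ with the largest $\ell_k\tau(w_k)$ and discard the others.
\end{itemize}
For a leg that survives (D1),
\begin{equation}\label{eq:survive}
\chi_k\text{ meets the $s$-grid}\quad\Longrightarrow\quad\ell_k>s/P.
\end{equation}

\begin{lemma}[Discarded legs]\label{lem:discard}
The expected cost of serving the discarded legs directly is $o(1)(\OPT+\M[\chi])$.
\end{lemma}

\begin{proof}
Leg $k$ costs at most $A\ell_k\tau(w_k)$. It is discarded by (D1) with probability $O(1/P)$, so by (L2) this rule costs $o(1)\OPT$ in expectation.

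For (D2) we exhibit, for each cube $Q$, at most $g^{d+1}$ \emph{exceptional} legs such that the sum of $\ell_k\tau(w_k)$ over all other survivors of (D1) is $O(\Phi)$. The choice made by (D2) is at least as good, so Lemma~\ref{lem:light} then concludes the proof.

Let $Q$ have side $2s$ and consider the survivors with $Q_k=Q$. Their paths meet the boundary of a child of $Q$, so $\ell_k>s/P$. Their end points are distinct points of $(\ell_k/P)\Z^d$ in $Q$, so $\ell_k\leq2Ps$.
By (L1), only $O(g^d+\log P)$ of them have $\ell_k>s/g$, and we declare these exceptional.

For each of the others choose a tile $f_k$ of side $\ell_k$ which meets $\chi_k$ and lies in the boundary of a child of $Q$. By (L1) each tile is chosen $O(1)$ times.
The leg is also exceptional if no tile of side less than $s/g$ containing $f_k$ is light. In that case $f_k$ is determined by its side and by one of $O(g^{d-1})$ tiles of side $s/g$, so there are $O(g^{d-1}\log P)$ such legs. For large $n$ we have at most $g^{d+1}$ exceptional legs in all.

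For any other leg let $f$ be the smallest light tile containing $f_k$. It occurs in $\Phi$, and $w_k\leq w(f)$ because $\ell_k>s/P\geq s(f)/P$.
The tile $f_k$ is reached from $f$ through heavy children, so $f$ and $\ell_k$ determine it. Summing over the levels $\ell_k\leq s(f)$, the legs associated with $f$ contribute $O(s(f)\tau(w(f)))$, taken over all cubes $Q$ together.
\end{proof}

\begin{definition}[Hierarchical network]
Let $Q$ be a cube of side $s$ other than the root. Its \emph{terminals} are the end points in $Q$ of kept legs with $Q_k\supsetneq Q$.
A choice of \emph{portals} for $Q$ picks, for each tile $f\subset\partial Q$ of side $s/g$, the centre of one of the subtiles of $f$ of side $s/(gP)$.
Let $V_Q$ consist of formal copies, private to $Q$, of its terminals and portals. For the root put $V_Q=\emptyset$. The \emph{bag} of $Q$ is the union of $V_Q$ and the sets $V_{Q'}$ of its children.

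A \emph{hierarchical network} consists of a choice of portals for all cubes and, for each cube, a set of straight cables between members of its bag, at most one for each pair. Cables of length zero are allowed. Its \emph{energy} is the building cost plus $\sum w_k\,\delta(p_k,q_k)$, summed over the kept legs. Here $\delta$ is the friction distance in the abstract graph of cables, and $p_k,q_k$ stand for the copies belonging to the children of $Q_k$.
\end{definition}

Drawing the cables in $\R^d$ gives an ordinary network whose energy for the kept legs is no larger. We also claim that
\begin{equation}\label{eq:bag}
\#V_Q=O(g^{d+1}).
\end{equation}
There are $2dg^{d-1}$ portals. The legs with $\ell_k\geq Ps$ have their end points in $s\Z^d$, and so give at most one terminal. Those with $s\leq\ell_k<Ps$ give $O(\log P)$ terminals by (L1).
If $\ell_k<s$, the other end of the leg lies in one of $O(1)$ cubes of side $s$ near $Q$. This leaves $O(1)$ possibilities for $Q_k$, and (D2) yields \eqref{eq:bag}.

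\begin{lemma}[Existence of a good hierarchical network]\label{lem:structure}
There is a hierarchical network, depending on $\omega$, with expected energy at most $(1+o(1))\M[\chi]+o(1)\OPT$.
\end{lemma}

\begin{proof}
For a tile $f$ let $z_f$ be the centre of the tile reached from $f$ by $\log_2P$ steps to heavy children. We use these points as portals. If $\hat f$ is the parent of $f$, then
\begin{equation}\label{eq:portal}
|z_f-z_{\hat f}|\leq Cs(f)\ \text{ if $f$ is light},\qquad|z_f-z_{\hat f}|\leq Cs(f)/P\ \text{ if $f$ is heavy}.
\end{equation}

We turn the path of each kept leg into a walk through the bags.
Suppose that $\chi_k$ passes from a leaf $Q^0$ to a leaf $\tilde Q^0$ at the point $x$. Let $Q^0,\ldots,Q^t$ and $\tilde Q^0,\ldots,\tilde Q^t$ be their chains of ancestors, ending with two distinct siblings.
Each pair $Q^i,\tilde Q^i$ shares a facet containing $x$. Let $f_i\ni x$ be the tile of this facet whose side is $1/g$ times that of the cubes.
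The walk ascends through the portals $z_{f_0},\ldots,z_{f_t}$ of $Q^0,\ldots,Q^t$, passes to $\tilde Q^t$ by a cable of length zero, and descends through the corresponding portals of $\tilde Q^t,\ldots,\tilde Q^0$.
Within a leaf, it goes straight from the portal or terminal where it enters to the one where it leaves. At its two ends, cables of length zero connect the copies of $p_k$ and of $q_k$ down to the leaves.

Erase the loops of these walks and give each used cable the best type for its load. The energy is then at most the sum over the cables of length times $\tau(\text{load})$. We estimate this sum by subadditivity.

\emph{Cables between $z_f$ and $z_{\hat f}$.} There are at most two for each $f$, and by \eqref{eq:survive} their load is at most $w(f)$.
By \eqref{eq:portal} the light tiles cost at most $C\Phi$. Since $\tau(w(f))\leq\sum_{x\in f}\tau(m_\chi(x))$, the heavy tiles cost at most $C\sum_ssX_s/(gP)$, where $s$ runs over the $O(\log n)$ sides of cubes.
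Both have expectation $o(1)\M[\chi]$.

\emph{Leaves without a corner.} Here $\chi$ consists of disjoint chords of constant load, and each end of a chord is moved by at most $Cs_0/g$. These cables cost at most $\M[\chi]+Cs_0X_{s_0}/g$, which has expectation $(1+o(1))\M[\chi]$.

\emph{Leaves with a corner.} Their number, and by \eqref{eq:bag} the number of their cables, is bounded by a power of $n$ independent of $s_0$. So is $\tau(\sum_kw_k)$. We fix $s_0=n^{-O(1)}$ so small that these cables cost at most $1/n\leq\OPT/n$.
\end{proof}

In the last step we return to the network formulation, in which a cube interacts with its complement only through distances.

\begin{lemma}[Dynamic programme]\label{lem:dp}
A hierarchical network whose energy is within a factor $1+o(1)$ and an additive term $1/n$ of the minimum can be computed in polynomial time.
\end{lemma}

\begin{proof}
There are $n^{O(1)}$ cubes and $n^{O(1)}$ possible cables. We may thus round all cable lengths up to multiples of some $n^{-O(1)}$, raising the minimal energy by at most $1/(2n)$.
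A finite nonzero distance in any subgraph of a hierarchical network then lies in $[b_in^{-\beta},b_in^\beta]$ for some type $i$ with $b_i>0$, where $\beta=O(1)$.
Let $\mathcal R$ consist of $0$, $\infty$, and the integer powers of $1+1/P$ in the intervals $[b_in^{-\beta},2b_in^\beta]$. It has $(\log n)^{O(1)}$ elements.

A \emph{state} of $Q$ is a choice of portals together with two symmetric matrices $\rho_Q^-,\rho_Q^+:V_Q\times V_Q\to\mathcal R$.
The first is to bound the distances using only cables of $Q$ and its descendants, and the second those in the whole network.
Suppose that states of $Q$ and its children and the cables of $Q$ are given. Let $G_Q^-$ be the weighted graph on the bag of $Q$ formed by these cables and the matrices $\rho^-_{Q'}$ of the children. Let $G_Q^+$ be $G_Q^-$ together with the matrix $\rho_Q^+$.
The choice is \emph{consistent} if
\[
\rho_Q^-\geq\dist_{G_Q^-}\ \text{ on }V_Q,\qquad\rho_{Q'}^+\geq\dist_{G_Q^+}\ \text{ on }V_{Q'}\text{ for every child }Q'.
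\]
Its \emph{charge} is the building cost of the cables of $Q$ plus $\sum w_k\dist_{G_Q^+}(p_k,q_k)$, summed over the kept legs with $Q_k=Q$.

By \eqref{eq:bag} the number of such choices for one cube is
\[
(\log n)^{O(g^{2d+2})}=\exp\big((\log\log n)^{O(1)}\big)=n^{o(1)}.
\]
Hence an everywhere consistent choice of least total charge is found in polynomial time by dynamic programming over the tree of cubes.

For any consistent choice, induction from the leaves shows that the $\rho^-$ are upper bounds for true distances. Induction from the root then shows the same for the $\rho^+$. The energy is thus at most the total charge.

Conversely, take an optimal hierarchical network. The cables of $Q$ and its descendants meet the other cables only in $V_Q$. Therefore the exact distance matrices satisfy the consistency conditions with equality, and with them the total charge equals the energy.
Now define the $\rho^-$ from the leaves upwards, and then the $\rho^+$ from the root downwards, by rounding the right-hand sides up to powers of $1+1/P$, leaving $0$ and $\infty$ unchanged.
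The errors accumulate to a factor $(1+1/P)^{O(\log n)}=1+o(1)$. So all entries lie in $\mathcal R$, and the total charge is at most $1+o(1)$ times the energy.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layered}]
Output the network of Lemma~\ref{lem:dp}, together with the direct cables for the displaced end points and for the discarded legs. By Lemmas~\ref{lem:discard}, \ref{lem:structure}, and \ref{lem:dp}, its expected energy is at most $(1+o(1))\M[\chi]+o(1)\OPT$. For large $n$ this is the assertion.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:normal} we may assume the instance to be normalised.
Let $S^0$ serve every demand directly. Since $|x_j-y_j|\tau(m_j)\leq\OPT$ for each $j$, we have $\En[S^0]\leq n\,\OPT$.
Given $S^t$, compute a layered instance by Proposition~\ref{prop:hubs}, and let $S^{t+1}$ be the network returned for it by Proposition~\ref{prop:layered}. Its size is bounded by a polynomial in $n$ that does not depend on $S^t$. Then
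\[
\Ex\,\En[S^{t+1}]\leq(1+\varepsilon)\big((1+3\varepsilon)\OPT+\varepsilon\,\Ex\,\En[S^t]\big)+\varepsilon\OPT
\leq(1+6\varepsilon)\OPT+2\varepsilon\,\Ex\,\En[S^t].
\]
As $\varepsilon\leq\frac14$, after $t=\lceil\log_2(n/\varepsilon)\rceil$ rounds we have $\Ex\,\En[S^t]\leq(1+17\varepsilon)\OPT$.
By \eqref{eq:equiv}, loop-free shortest paths in $S^t$ form a pattern of no greater cost. Replacing $\varepsilon$ by $\varepsilon/C$ concludes the proof.
\end{proof}

\end{document}
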